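\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Best constant in Calder\'on's commutator inequality]{The best constant in Calder\'on's commutator inequality and analytic projections on Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the best constant in Calder\'on's inequality
$$\big\|[(-\Delta)^{1/2},A]f\big\|_{L^2(\R^n)}\le c\,\|\nabla A\|_{\infty}\|f\|_{L^2(\R^n)},$$
where $A$ is a real Lipschitz function. It is a number $c_*\approx 2.115$, defined by an explicit differential equation, and it does not depend on $n$. The same number is the best constant on every closed manifold of non-negative Ricci curvature and, on the line, for complex-valued $A$. The upper bound comes from a pointwise inequality for harmonic extensions, and the lower bound from lacunary products.

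The method also gives the exact leading term in the growth of the norms of the Cauchy singular integral and of the analytic and co-analytic projections on graphs with a small Lipschitz constant.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

\subsection{Analytic projections and Calder\'on's commutator}
Let $P_+$ and $P_-$ be the analytic and co-analytic projections on the real line, that is, the Fourier multipliers of the half-lines $\xi>0$ and $\xi<0$. Pichorides \cite{PICH} computed the $L^p$ norm of the Hilbert transform, and Hollenbeck and Verbitsky \cite{HV1} computed that of $P_\pm$. Melentijevi\'c \cite{MEL} proved the finer inequalities for the pair $(P_+f,P_-f)$ conjectured in \cite{HV2}, for $p\geq2$ and $1<p\le\frac43$. Each of these proofs integrates a pointwise inequality with a well chosen subharmonic or plurisubharmonic minorant.

Now replace the line by the graph $\Gamma=\{x+iA(x)\}$ of a real Lipschitz function. The projections become
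$$P_\pm^\Gamma=\tfrac12(I\pm S_\Gamma),\qquad S_\Gamma f(z)=\frac1{\pi i}\,\mathrm{p.v.}\int_\Gamma\frac{f(\zeta)}{\zeta-z}\,d\zeta .$$
They are no longer orthogonal, so already their $L^2$ norms are in question. Expanding the kernel in powers of $A$, one first meets Calder\'on's commutator
$$\frac1\pi\,\mathrm{p.v.}\int_\R\frac{A(x)-A(y)}{(x-y)^2}f(y)\,dy .$$
This is the case $n=1$ of the operator
$$[\Lambda,A]f=\Lambda(Af)-A\Lambda f=\frac{\Gamma(\frac{n+1}2)}{\pi^{\frac{n+1}2}}\,\mathrm{p.v.}\int_{\R^n}\frac{A(x)-A(y)}{|x-y|^{n+1}}f(y)\,dy,\quad \Lambda=(-\Delta)^{\frac12}.$$
Calder\'on \cite{CAL1} proved that
\begin{equation}\label{eq:cal}
\|[\Lambda,A]f\|_{L^2(\R^n)}\le c_n\|\nabla A\|_\infty\|f\|_{L^2(\R^n)}.
\end{equation}
The boundedness of $S_\Gamma$ was obtained later, by Calder\'on \cite{CAL2} for small $\|A'\|_\infty$ and by Coifman, McIntosh and Meyer \cite{CMM} in general.

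\subsection{Statement of the problem and recent progress}
Our problem is to find the least constant $c_n$ in \eqref{eq:cal}. The inequality has many proofs; see \cite{CM,DJ,MURAI}. We know of no determination of $c_n$ for any $n$, and of no bound for it independent of $n$. The method of rotations gives the exact norm of each Riesz transform \cite{IM}, but here it yields only $c_n\le C\sqrt n\,c_1$.

Several exact constants have been found recently. Fu and Li \cite{FULI} settled the contractivity conjecture for the Riesz projection, Long \cite{LONG} treated the noncommutative Hilbert transform and Riesz projection and the Riesz--Titchmarsh transform, and the norm of the Beurling--Ahlfors transform was determined in \cite{BA}. Each of these results concerns a fixed multiplier. In \eqref{eq:cal} the operator itself has to be optimized over all Lipschitz functions.

\section{\textbf{Main results and corollaries}}

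Let $\Omega$ be the maximal solution, in the region $\Omega>|m|$, of
\begin{equation}\label{eq:ode}
\Omega''=\frac{(\Omega'-1)^2}{\Omega-m}+\frac{(\Omega'+1)^2}{\Omega+m},\qquad \Omega(0)=1,\quad\Omega'(0)=0.
\end{equation}
It is even, convex and real-analytic. By Lemma \ref{lem:omega} below, the function $\Omega-m\Omega'$ has exactly one positive zero $m_*$. We put
\begin{equation}\label{eq:cstar}
c_*=\min_{m>0}\frac{\Omega(m)}m=\frac{\Omega(m_*)}{m_*}=\Omega'(m_*).
\end{equation}
Numerical summation of the series $\Omega=1+m^2+\frac15m^6-\frac1{35}m^8+\frac2{35}m^{10}-\cdots$ gives $m_*\approx0.82$ and $c_*\approx2.115$. No proof uses these decimals.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and let $A$ be a real-valued Lipschitz function on $\R^n$. Then
\begin{equation}\label{eq:main}
\|[\Lambda,A]f\|_{2}\le c_*\|\nabla A\|_\infty\|f\|_{2}.
\end{equation}
The constant $c_*$ is best possible for every $n$. For $n=1$ the inequality also holds for complex-valued $A$.
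\end{theorem}

\begin{theorem}\label{thm:manifold}
Let $M$ be a closed connected Riemannian manifold with $\Ric\geq0$, and let $\Lambda=(-\Delta_M)^{1/2}$. Then \eqref{eq:main} holds for all real-valued Lipschitz functions $A$ on $M$. The constant $c_*$ is best possible on each such $M$.
\end{theorem}

Our third result concerns $L^2(\Gamma)$, taken with respect to arc length. Put
$$\lambda_*=\min_{m>0}\frac{\cosh m}{m}=1.5088\ldots$$

\begin{theorem}\label{thm:cauchy}
As $L\to0$,
\begin{align*}
\sup\|S_\Gamma\|_{L^2(\Gamma)\to L^2(\Gamma)}&=1+\lambda_*L+O(L^2),\\
\sup\|P^\Gamma_\pm\|_{L^2(\Gamma)\to L^2(\Gamma)}&=1+\tfrac12\lambda_*^2L^2+O(L^3),
\end{align*}
where the suprema are over the graphs of real functions with $\|A'\|_\infty\le L$.
\end{theorem}

Theorem \ref{thm:main} also covers the relativistic kinetic energy.

\begin{corollary}
For $\mu>0$ and real Lipschitz $A$ on $\R^n$, the commutator $[(\mu^2-\Delta)^{1/2},A]$ has $L^2$ norm at most $c_*\|\nabla A\|_\infty$. The constant is best possible.
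\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} in $\R^{n+1}$ to $A(x)$ and $f(x)\varphi(\eps t)e^{i\mu t}$, with Schwartz functions $f,\varphi$, and let $\eps\to0$. By dilation the best constant does not depend on $\mu$. Letting $\mu\to0$ shows that it is at least $c_*$.
\end{proof}

We keep the plan of \cite{HV1,MEL}, in which a norm estimate is reduced to one pointwise inequality. The use of a function of a bounded harmonic function as a weight in Green's formula comes from Uchiyama's lemma and the Bellman function method; see \cite{PTW,VV}. The use of Bochner's formula for harmonic extensions follows Bakry \cite{BAKRY}. Our test functions are a variant of Riesz products, with frequencies chosen as in Bourgain's transference argument \cite{BOURGAIN}. The new ingredients are the weight $\Omega$ and a divergence term which removes the dimension at no cost in the constant.

Section 3 contains the reduction to the pointwise inequality, which is proved in Sections 4 and 5. Complex-valued $A$ are treated in Section 6, sharpness in Section 7, and Theorem \ref{thm:cauchy} in Section 8. We do not find the $L^p$ norm of the commutator for $p\neq2$, or the exact value of $\sup\|S_\Gamma\|$ for a fixed $L$.

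\section{\textbf{Theorems \ref{thm:main} and \ref{thm:manifold} via a pointwise inequality}}

In Sections 3--5, $M$ is either $\R^n$ or a manifold as in Theorem \ref{thm:manifold}, and $A$ is real. Put $T_A=i[\Lambda,A]$. It is defined by the Hermitian form
\begin{equation}\label{eq:form}
\langle T_Af,f\rangle=2\int_MA\,\Im(\bar f\Lambda f),
\end{equation}
where $f$ is smooth, and Schwartz if $M=\R^n$. Since $T_{-A}=-T_A$, the estimate \eqref{eq:main} follows once we show that
\begin{equation}\label{eq:goal}
\langle T_Af,f\rangle\le\Omega(m_*)\|f\|_2^2\qquad\text{whenever }\|\nabla A\|_\infty\le m_*.
\end{equation}

We may assume that $A$ is smooth and compactly supported. On $\R^n$, multiply $A$ by the cutoff equal to $1$ for $|x|\le R$, to $2-\log|x|/\log R$ for $R\le|x|\le R^2$, and to $0$ elsewhere, and then mollify. This increases $\|\nabla A\|_\infty$ by $O(1/\log R)$ at most, and \eqref{eq:form} converges. On a closed manifold use $e^{t\Delta}A$ and the standard estimate $\|\nabla e^{t\Delta}A\|_\infty\le\|\nabla A\|_\infty$, valid when $\Ric\geq0$ (see \cite{BAKRY}). On $\R^n$ we may also assume that $\hat f\in C_c^\infty(\R^n\setminus\{0\})$, since such functions are dense in the Sobolev space $H^1$.

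Extend both functions harmonically to $M\times(0,\infty)$:
$$u(\cdot,y)=e^{-y\Lambda}f,\qquad A(\cdot,y)=e^{-y\Lambda}A.$$
The symbols $\nabla$, $\dv$, $\Delta$ refer to $x\in M$ only, and $\Delta_{x,y}=\Delta+\partial_y^2$. Put
$$a=\nabla A,\qquad m=|a|,\qquad b=\partial_ya,\qquad H=\nabla^2A,\qquad\tau=\Delta A=-A_{yy}.$$
The operator $e^{-y\Lambda}$ is an average of the operators $e^{t\Delta}$, so $m\le m_*$ everywhere.

On $\R^n$ the function $u$ and its derivatives decay rapidly in $x$ and exponentially in $y$, and all derivatives of $A$ are bounded. On a closed manifold, $u$ and $A$ tend exponentially to constants, together with their derivatives. This justifies all integrations by parts below.

\begin{lemma}\label{lem:identity}
Let $J=\Im(\bar u\nabla u)$, $j=\Im(\bar uu_y)$ and
$$W=\tau j-b\cdot J-a\cdot\Im(\bar u_y\nabla u).$$
Then
\begin{equation}\label{eq:identity}
\langle T_Af,f\rangle=4\int_0^\infty\!\!\int_MyW\,dx\,dy.
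\end{equation}
\end{lemma}
\begin{proof}
Let $\Phi(y)=\int_MAj\,dx$. By \eqref{eq:form}, $\langle T_Af,f\rangle=-2\Phi(0)=-2\int_0^\infty y\Phi''\,dy$. We have
$$j_y=-\dv J,\qquad J_y=\nabla j+2\Im(\bar u_y\nabla u),$$
the first identity because $u$ is harmonic. Hence $\Phi'=\int_M(A_yj+a\cdot J)$, and
$$\Phi''=\int_M\big(-\tau j-A_y\dv J+b\cdot J+a\cdot\nabla j+2a\cdot\Im(\bar u_y\nabla u)\big)=-2\int_MW.\qedhere$$
\end{proof}

The main step is the following inequality. The even real-analytic function $\psi$ in it is defined in Section 4.

\begin{lemma}\label{lem:pointwise}
At every point of $M\times(0,\infty)$,
\begin{equation}\label{eq:pointwise}
4W\le\Delta_{x,y}\big(\Omega(m)|u|^2\big)+2\dv\big(\psi(m)|u|^2(\tau a-Ha)\big).
\end{equation}
\end{lemma}

Both $\Omega(m)$ and $\psi(m)$ are smooth functions of the vector $a$. Put $E(y)=\int_M\Omega(m)|u|^2dx$. The divergence in \eqref{eq:pointwise} integrates to zero over $M$. So Lemmas \ref{lem:identity} and \ref{lem:pointwise} give
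$$\langle T_Af,f\rangle\le\int_0^\infty yE''(y)\,dy=E(0)-E(\infty)\le\Omega(m_*)\|f\|_2^2,$$
which is \eqref{eq:goal}.

\section{\textbf{The functions $\Omega$ and $\psi$}}

We write
$$D=\Omega^2-m^2,\qquad Z=\Omega-m\Omega',\qquad \kappa=\frac{\Omega'}{2m},\quad\kappa(0)=1.$$
For $v,w\in\R^2$ let
$$\mathbf G=\begin{pmatrix}\Omega&m\\m&\Omega\end{pmatrix},\qquad q(v,w)=v\cdot\mathbf G^{-1}w=\frac{\Omega(v_1w_1+v_2w_2)-m(v_1w_2+v_2w_1)}D,$$
and $q(v)=q(v,v)$. The matrix $\mathbf G$ is positive definite. With $\mathbf p=(\Omega',1)$, equation \eqref{eq:ode} reads
\begin{equation}\label{eq:odeq}
\tfrac12\Omega''=q(\mathbf p)=\frac{\Omega(1+\Omega'^2)-2m\Omega'}{D}.
\end{equation}

\begin{lemma}\label{lem:omega}
The function $Z$ has exactly one positive zero $m_*$, and \eqref{eq:cstar} holds. On $[0,m_*]$ we have $\kappa\geq\Omega/D\geq1/\Omega$.
\end{lemma}
\begin{proof}
Let $m\geq0$. The Cauchy--Schwarz inequality and \eqref{eq:ode} give
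$$4=\big((\Omega'+1)-(\Omega'-1)\big)^2\le2\Omega\Omega''.$$
Thus $(\Omega\Omega')'\geq2$ and $\Omega\Omega'\geq2m$. It follows that $D'\geq0$ and $D\geq1$. By \eqref{eq:odeq},
$$(\Omega'D-2m\Omega)'=4\Omega'(\Omega\Omega'-2m)\geq0,$$
which proves $\kappa\geq\Omega/D$. The bound $\Omega/D\geq1/\Omega$ is obvious.

Since $Z'=-m\Omega''<0$, there is at most one positive zero. Suppose that there is none. Then $(\Omega/m)'=-Z/m^2<0$, so $0\le\Omega'\le\Omega/m\le C$ away from $m=0$. Together with $D\geq1$, this shows that the solution exists for all $m>0$. But then $Z'\le-2m/\Omega\le-2/C$ for large $m$, contradicting $Z>0$. Finally, \eqref{eq:cstar} follows from $(\Omega/m)'=-Z/m^2$.
\end{proof}

Define
\begin{equation}\label{eq:psi}
\psi(m)=\frac{D(m)}{m^2}\int_0^m\frac{2sZ(s)}{D(s)^2}\,ds,\qquad\chi=m\psi'+2\psi,\qquad\mathbf r=(m\psi,1).
\end{equation}
The function $\psi$ is even and real-analytic, and $\psi(0)=1$.

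\begin{lemma}\label{lem:psi}
On $[0,m_*]$ we have $\chi=2q(\mathbf p,\mathbf r)$ and $q(\mathbf r)\le\psi\le\kappa$.
\end{lemma}
\begin{proof}
Differentiating $m^2\psi/D$ gives
$$\chi=\frac{2Z+m\psi D'}D=\frac{2\big(\Omega-m\Omega'+m\psi(\Omega\Omega'-m)\big)}D=2q(\mathbf p,\mathbf r).$$
Combined with \eqref{eq:odeq}, this yields
\begin{equation}\label{eq:square}
\tfrac12\Omega''-\chi=q(\mathbf p-\mathbf r)-q(\mathbf r).
\end{equation}

The function $R=m^2/D$ has derivative $2m\Omega Z/D^2\geq0$ on $[0,m_*]$, and \eqref{eq:psi} says that $R\psi=\int_0^mR'/\Omega$. Since $\Omega$ increases, we get $\psi\geq1/\Omega$. Direct calculation and \eqref{eq:square} give
\begin{align*}
\psi-q(\mathbf r)&=\frac{(\Omega\psi-1)(\Omega-m^2\psi)}D,\\
(\Omega'-2m\psi)'&=2q(\mathbf p-\mathbf r)+2\big(\psi-q(\mathbf r)\big).
\end{align*}
So on any interval $[0,m_1]\subset[0,m_*]$ on which $\Omega\geq m^2\psi$, we have $\psi\geq q(\mathbf r)$, and then $\Omega'\geq2m\psi$. These are the required inequalities. They imply
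$$\Omega\geq m\Omega'\geq2m^2\psi,$$
so the inequality $\Omega\geq m^2\psi$ is strict at $m_1$. It holds near $0$, and therefore, by continuity, on all of $[0,m_*]$.
\end{proof}

\section{\textbf{Proof of Lemma \ref{lem:pointwise}}}

Fix a point, and let $2Q$ be the right-hand side of \eqref{eq:pointwise} minus the left-hand side. Then $Q$ is a Hermitian form in $(u,\nabla u,u_y)$. By homogeneity and continuity we may take $u=1$.

Choose an orthonormal frame in which $a=me_1$; if $m=0$, any frame will do. Separate the first coordinate from the others by writing
$$\nabla u=(\xi_1,\xi')+i(\eta_1,\eta'),\qquad u_y=\xi_0+i\eta_0,\qquad b=(b_1,b'),\qquad H=\begin{pmatrix}h&k^{T}\\k&H'\end{pmatrix}.$$
Put $\sigma=\tau-h$ and $\rho=\Ric(a,a)\geq0$. For $n=1$ the primed quantities, $k$ and $\sigma$ are all zero. In this notation
\begin{equation}\label{eq:W}
-W=b_1\eta_1+b'\cdot\eta'-(h+\sigma)\eta_0+m(\xi_0\eta_1-\eta_0\xi_1).
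\end{equation}

Since $A$ is harmonic, Bochner's formula gives $\frac12\Delta_{x,y}m^2=|H|^2+|b|^2+\rho$. For $m>0$ we also have $\nabla m=(h,k)$ and $m_y=b_1$. Hence
\begin{equation}\label{eq:lap}
\begin{split}
\tfrac12\Delta_{x,y}\big(\Omega|u|^2\big)={}&\tfrac12\Omega''\big(h^2+|k|^2+b_1^2\big)+\kappa\big(|k|^2+|H'|^2+|b'|^2+\rho\big)\\
&+2\Omega'\big(h\xi_1+k\cdot\xi'+b_1\xi_0\big)+\Omega\big(|\nabla u|^2+|u_y|^2\big).
\end{split}
\end{equation}
At our point $\tau a-Ha=m(\sigma,-k)$. Bochner's formula on $M$ gives
$$\dv(\tau a-Ha)=\tau^2-|H|^2-\rho=2h\sigma+\sigma^2-2|k|^2-|H'|^2-\rho.$$
Therefore
\begin{equation}\label{eq:div}
\begin{split}
\dv\big(\psi|u|^2(\tau a-Ha)\big)={}&\chi\big(h\sigma-|k|^2\big)+\psi\big(\sigma^2-|H'|^2-\rho\big)\\
&+2m\psi\big(\sigma\xi_1-k\cdot\xi'\big).
\end{split}
\end{equation}
Formulas \eqref{eq:lap} and \eqref{eq:div} also hold for $m=0$, where $\frac12\Omega''=\kappa$ and $\chi=2\psi$.

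Now add \eqref{eq:lap}, \eqref{eq:div} and twice \eqref{eq:W}. With $X=(\xi_1,-\eta_0)$ and $Y=(\xi_0,\eta_1)$ we obtain
$$Q=Q_1+Q_2+Q_3+Q_4+(\kappa-\psi)\big(|H'|^2+\rho\big),$$
where
\begin{align*}
Q_1&=X\cdot\mathbf GX+2X\cdot(h\mathbf p+\sigma\mathbf r)+\tfrac12\Omega''h^2+\chi h\sigma+\psi\sigma^2,\\
Q_2&=Y\cdot\mathbf GY+2b_1Y\cdot\mathbf p+\tfrac12\Omega''b_1^2,\\
Q_3&=\Omega|\eta'|^2+2b'\cdot\eta'+\kappa|b'|^2,\\
Q_4&=\Omega|\xi'|^2+2(\Omega'-m\psi)\,k\cdot\xi'+\big(\tfrac12\Omega''+\kappa-\chi\big)|k|^2 .
\end{align*}
The term containing $\kappa-\psi$ is non-negative by Lemma \ref{lem:psi}. For $Q_1$ and $Q_2$ we use $X\cdot\mathbf GX+2X\cdot v\geq-q(v)$. By \eqref{eq:odeq} and Lemma \ref{lem:psi},
\begin{align*}
Q_1&\geq\big(\tfrac12\Omega''-q(\mathbf p)\big)h^2+\big(\chi-2q(\mathbf p,\mathbf r)\big)h\sigma+\big(\psi-q(\mathbf r)\big)\sigma^2\geq0,\\
Q_2&\geq\big(\tfrac12\Omega''-q(\mathbf p)\big)b_1^2=0 .
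\end{align*}
By Lemma \ref{lem:omega}, $Q_3\geq(\kappa-1/\Omega)|b'|^2\geq0$. Finally,
$$q(\mathbf p-\mathbf r)=\frac\Omega D(\Omega'-m\psi)^2\geq\frac{(\Omega'-m\psi)^2}{\Omega},$$
so \eqref{eq:square} and Lemma \ref{lem:psi} give $Q_4\geq(\kappa-q(\mathbf r))|k|^2\geq0$. Thus $Q\geq0$. \qed

\section{\textbf{Complex-valued functions $A$ on the line}}

Let $n=1$. Write $u=F+G$, where $F$ and $G$ are the harmonic extensions of $P_+f$ and $P_-f$. Put $F'=F_x$ and $G'=G_x$, so that $u_y=i(F'-G')$. For real $A$, with $\omega=a_x+ia_y$, the function $W$ of Lemma \ref{lem:identity} becomes
\begin{equation}\label{eq:W1}
W=\Re\big(\bar u(\omega F'-\bar\omega G')\big)+a\big(|F'|^2-|G'|^2\big).
\end{equation}

Now let $A=A_1+iA_2$ with $|A'|\le m_*$. The approximation of Section 3 applies unchanged. Put
$$\mathbf A=A_1\sigma_1+A_2\sigma_2=\begin{pmatrix}0&\bar A\\A&0\end{pmatrix},$$
where $\sigma_1,\sigma_2$ are the Pauli matrices. The operator $T_{\mathbf A}$ on $L^2(\R;\C^2)$ is symmetric and has the same norm as $T_A$. Extend $\mathbf A$ harmonically and put $\mathbf a=\mathbf A_x$, $\boldsymbol\omega=\mathbf a_x+i\mathbf a_y$ and $m=|A_x|$. Apply \eqref{eq:identity} and \eqref{eq:W1} to each of the two summands of $\mathbf A$, in a basis in which it is diagonal. We find that \eqref{eq:identity} holds for $\mathbf A$ and $\C^2$-valued $f$, with
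$$W=\Re\langle\boldsymbol\omega F'-\boldsymbol\omega^*G',u\rangle+\langle\mathbf aF',F'\rangle-\langle\mathbf aG',G'\rangle .$$
As in Section 3, it suffices to prove that $4W\le\Delta_{x,y}(\Omega(m)|u|^2)$.

The matrix $\mathbf a$ takes values in the real span of two anticommuting Hermitian involutions. After a constant unitary change of basis we therefore have, at a given point,
$$\mathbf a=\begin{pmatrix}m&0\\0&-m\end{pmatrix},\qquad\boldsymbol\omega=\begin{pmatrix}d&e\\e&-d\end{pmatrix},\qquad d,e\in\C,$$
where $d=m_x+im_y$ if $m>0$. Then $\Delta_{x,y}\Omega(m)=\Omega''|d|^2+2\kappa|e|^2$. With $N_1=\Omega'd-\boldsymbol\omega$ and $N_2=\Omega'\bar d+\boldsymbol\omega^*$,
\begin{align*}
\Delta_{x,y}(\Omega|u|^2)-4W={}&\big(\Omega''|d|^2+2\kappa|e|^2\big)|u|^2+4\Re\langle N_1F'+N_2G',u\rangle\\
&+4\langle(\Omega-\mathbf a)F',F'\rangle+4\langle(\Omega+\mathbf a)G',G'\rangle .
\end{align*}
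Minimizing over $F'$ and $G'$ replaces the last three terms by $-\langle Bu,u\rangle$, where
$$B=N_1(\Omega-\mathbf a)^{-1}N_1^*+N_2(\Omega+\mathbf a)^{-1}N_2^* .$$
The upper off-diagonal entries of the two summands are
$$\mp\Big(\frac{\Omega'-1}{\Omega-m}\,d\bar e+\frac{\Omega'+1}{\Omega+m}\,\bar de\Big),$$
and they cancel. By \eqref{eq:ode}, both diagonal entries of $B$ equal $\Omega''|d|^2+2\Omega|e|^2/D$. Lemma \ref{lem:omega} now gives
$$\Delta_{x,y}(\Omega|u|^2)-4W\geq2(\kappa-\Omega/D)|e|^2|u|^2\geq0 .$$
This proves \eqref{eq:main} for complex $A$ on the line.

\section{\textbf{Sharpness of the constant}}

We work on $\R^n$ with functions $A$ that depend only on $x_1$ and have a smooth $2\pi$-periodic derivative $a$. We write $T[a]$ for $T_A$; it depends linearly on $a$, which may be complex. For $k\in\mathbb Z$ the Fourier transform of $T[e^{ikx_1}]f$ at $\xi+ke_1$ equals $\mu(\xi,k)\hat f(\xi)$, where
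$$\mu(\xi,k)=\int_0^1\frac{\xi_1+tk}{|\xi+tke_1|}\,dt .$$
For $k\ne0$ this is $(|\xi+ke_1|-|\xi|)/k$. Since $|\mu|\le1$, we have $\|T[a]\|\le\sum_k|\hat a(k)|$. Put $e_N=e^{iNx_1}$ for $N\in\mathbb N$.

\begin{lemma}\label{lem:limit}
Let $f,g$ be Schwartz functions and $r,s,t\in\{-1,0,1\}$. As $N\to\infty$, the quantity $\langle T[ae_N^r](fe_N^s),ge_N^t\rangle$ tends to $0$ if $r+s\neq t$. If $r+s=t$ and $(s,t)\neq(0,0)$, it tends to $\sgn(s+t)\int af\bar g$.
\end{lemma}
\begin{proof}
By the bound just given we may take $a=e^{ikx_1}$. The quantity is then
$$(2\pi)^{-n}\int\mu(\xi+sNe_1,k+rN)\,\hat f(\xi)\,\overline{\hat g\big(\xi+(k+(r+s-t)N)e_1\big)}\,d\xi .$$
It tends to zero if $r+s\neq t$. If $r+s=t$, then $s$ and $t$ cannot have opposite signs, so the factor $\mu$ tends to $\sgn(s+t)$. The conclusion follows by dominated convergence.
\end{proof}

\subsection{\textit{A differential operator}}
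Fix $0<m_0<m_*$. On $[-m_0,m_0]$ define
\begin{gather*}
\alpha=\frac{1-\Omega'}{2(\Omega-m)},\qquad\gamma=-\frac{1+\Omega'}{2(\Omega+m)},\qquad w=m(\alpha^2-\gamma^2)+\alpha-\gamma,\\
\mathcal Gv=\tfrac14v''+(\alpha+\gamma)v'+(\alpha^2+\gamma^2)v .
\end{gather*}
If $v>|m|$ is any solution of the differential equation in \eqref{eq:ode}, then
$$\mathcal Gv-w=(v-m)\Big(\alpha+\frac{v'-1}{2(v-m)}\Big)^2+(v+m)\Big(\gamma+\frac{v'+1}{2(v+m)}\Big)^2 .$$
The functions $v=\lambda\Omega(m/\lambda)$ with $\lambda$ near $1$ are such solutions, and for them the right-hand side is $O((\lambda-1)^2)$. Setting $\lambda=1$ gives $\mathcal G\Omega=w$, and differentiating at $\lambda=1$ gives $\mathcal GZ=0$. Since $\alpha$ and $\gamma$ have no common zero, we have
\begin{equation}\label{eq:G}
\mathcal G1>0,\qquad\mathcal GZ=0,\qquad\mathcal G(m\Omega')=w .
\end{equation}

\subsection{\textit{The test functions}}
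Let $0<\delta<1/(2m_0)$. Start from $a_0=0$ and a Schwartz function $f_0$ of norm one. Given $a_\nu$ and $f_\nu$, put $\eps_\nu=\delta(m_0^2-a_\nu^2)$ and
$$a_{\nu+1}=a_\nu+\eps_\nu\cos Nx_1,\qquad f_{\nu+1}=f_\nu\big(1+\eps_\nu\alpha(a_\nu)e_N+\eps_\nu\gamma(a_\nu)\bar e_N\big),$$
where the integer $N=N_\nu$ is chosen below. By induction, $a_\nu$ is smooth and periodic, $|a_\nu|<m_0$, and $f_\nu$ is a Schwartz function. Put
$$I_\nu(v)=\int v(a_\nu)|f_\nu|^2,\qquad L_\nu=\langle T[a_\nu]f_\nu,f_\nu\rangle,\qquad s_\nu=\int\eps_\nu^2|f_\nu|^2 .$$
In what follows, constants depend only on $m_0$.

By Lemma \ref{lem:limit}, as $N\to\infty$,
$$L_{\nu+1}-L_\nu\to\int\eps_\nu^2\,w(a_\nu)|f_\nu|^2 .$$
By the Riemann--Lebesgue lemma, the limit of $I_{\nu+1}(v)$ is obtained by replacing $Nx_1$ with an independent angle $\theta$ and averaging over $\theta$. For smooth $v$, Taylor's formula gives
$$\frac1{2\pi}\int_0^{2\pi}v(m+\eps\cos\theta)\,\big|1+\eps\alpha e^{i\theta}+\eps\gamma e^{-i\theta}\big|^2d\theta=v(m)+\eps^2\mathcal Gv(m)+O(\eps^3).$$
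Thus, provided $s_\nu>0$, we can choose $N_\nu$ so large that
\begin{equation}\label{eq:steps}
\begin{split}
L_{\nu+1}-L_\nu&=\int\eps_\nu^2\,w(a_\nu)|f_\nu|^2+O(\delta s_\nu),\\
I_{\nu+1}(v)-I_\nu(v)&=\int\eps_\nu^2\,(\mathcal Gv)(a_\nu)|f_\nu|^2+O(\delta s_\nu)\qquad(v=1,\ Z,\ m\Omega').
\end{split}
\end{equation}
For small $\delta$ the sequence $I_\nu(1)$ increases, by \eqref{eq:G}. So $s_\nu>0$ at every step.

\subsection{\textit{The lower bound}}
Let $\Sigma_\nu=s_0+\dots+s_{\nu-1}$. Summing \eqref{eq:steps} and using \eqref{eq:G}, we get, for small $\delta$ and some $c>0$,
$$I_\nu(1)\geq1+c\Sigma_\nu,\qquad Z(m_0)I_\nu(1)\le I_\nu(Z)\le1+C\delta\Sigma_\nu .$$
Since $Z(m_0)>0$, both $\Sigma_\nu$ and $I_\nu(1)$ are bounded, uniformly in $\nu$ and in small $\delta$. In particular $s_\nu\to0$. By the Cauchy--Schwarz inequality,
$$I_\nu(m_0^2-m^2)\le\delta^{-1}\big(s_\nu I_\nu(1)\big)^{1/2}\to0 .$$
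The function $m\Omega'(m)$ is even and smooth, so it differs from $m_0\Omega'(m_0)$ by at most $C(m_0^2-m^2)$. Using \eqref{eq:G} and \eqref{eq:steps} once more, we find
$$L_\nu=I_\nu(m\Omega')+O(\delta)=m_0\Omega'(m_0)I_\nu(1)+O(\delta)+o(1)\qquad(\nu\to\infty).$$
Now $\|a_\nu\|_\infty\le m_0$ and $I_\nu(1)=\|f_\nu\|_2^2\geq1$. Hence the best constant in \eqref{eq:main} is at least $\Omega'(m_0)-O(\delta)$. Letting $\delta\to0$ and then $m_0\to m_*$ gives the lower bound $\Omega'(m_*)=c_*$. Theorem \ref{thm:main} is proved.

\subsection{\textit{Closed manifolds}}
By the approximation in Section 3, the Euclidean constant is approached by pairs $A,f\in C_c^\infty(\R^n)$. In normal coordinates at a point of $M$ put
$$A^\eps(x)=\eps A(x/\eps),\qquad f^\eps(x)=\eps^{-n/2}f(x/\eps).$$
Then $\|\nabla A^\eps\|_\infty\to\|\nabla A\|_\infty$ and $\|f^\eps\|_2\to\|f\|_2$ as $\eps\to0$.

By Seeley's theorem \cite{SEELEY}, $\Lambda$ is a classical pseudodifferential operator of order one whose principal symbol is the length of the covector. So its local symbol $\ell$ satisfies $\eps\ell(\eps x,\xi/\eps)\to|\xi|$, with the majorant $C(1+|\xi|)$. By dominated convergence, the form \eqref{eq:form} for $A^\eps,f^\eps$ on $M$ tends to the Euclidean form for $A,f$. This completes the proof of Theorem \ref{thm:manifold}.

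\section{\textbf{Proof of Theorem \ref{thm:cauchy}}}

Let $n=1$, $a=A'$, $\|a\|_\infty\le L$ and $z(x)=x+iA(x)$. The unitary map $f\mapsto\sqrt{z'}\,f\circ z$ carries $S_\Gamma$ to the operator $S$ on $L^2(\R)$ with kernel
$$\frac1{\pi i}\,\frac{\sqrt{z'(x)}\sqrt{z'(y)}}{z(y)-z(x)} .$$
By \cite{CAL2,CMM}, the operator with kernel $(A(x)-A(y))^k/(x-y)^{k+1}$ has $L^2$ norm at most $C^{k+1}L^k$, with an absolute constant $C$. Expanding the kernel of $S$, with $S_0=P_+-P_-$, we get
$$S=S_0+\tfrac i2(aS_0+S_0a)+[\Lambda,A]+O(L^2)=S_0-iK_a+O(L^2)$$
in operator norm, where
$$K_a=T_A-P_+aP_++P_-aP_- .$$
Both $S_0$ and $K_a$ are self-adjoint. Thus $K_a$ is the linearization of the Kerzman--Stein operator \cite{KS}.

Since $S^2=I$, the operator $S$ has the form $\left(\begin{smallmatrix}I&2X\\0&-I\end{smallmatrix}\right)$ with respect to the range of $I+S$ and its orthogonal complement. It follows that
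$$\|X\|=\tfrac12\|S-S^*\|=\|K_a\|+O(L^2),$$
and that
$$\|S_\Gamma\|=\|X\|+\sqrt{1+\|X\|^2},\qquad\|P_\pm^\Gamma\|=\sqrt{1+\|X\|^2}.$$
So Theorem \ref{thm:cauchy} follows from the next lemma.

\begin{lemma}
For real $a$ we have $\|K_a\|\le\lambda_*\|a\|_\infty$, and $\lambda_*$ is best possible.
\end{lemma}
\begin{proof}
\emph{Upper bound.} We approximate as in Section 3 and use the notation of Section 6. From \eqref{eq:form} and $\Lambda P_\pm=\mp i\partial_xP_\pm$ we get $P_\pm T_AP_\pm=\pm P_\pm aP_\pm$. Apply \eqref{eq:identity} and \eqref{eq:W1} to $f$, $P_+f$ and $P_-f$, and subtract. This gives
$$\langle K_af,f\rangle=4\int_0^\infty\!\!\int_\R yW_0\,dx\,dy,\qquad W_0=\Re\big(\omega\bar GF'-\bar\omega\bar FG'\big).$$
Put
\begin{equation}\label{eq:UV}
U=\frac{G-F\sinh a}{2\cosh a},\qquad V=-\frac{F+G\sinh a}{2\cosh a}.
\end{equation}
Then $|U|^2+|V|^2=\frac14(|F|^2+|G|^2)$. Moreover,
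\begin{align*}
\Delta_{x,y}\big((|F|^2+|G|^2)\cosh a\big)={}&\big(|\omega|^2(|F|^2+|G|^2)+4|F'|^2+4|G'|^2\big)\cosh a\\
&+4\Re\big(\omega\bar FF'+\bar\omega\bar GG'\big)\sinh a .
\end{align*}
Consequently
$$\Delta_{x,y}\big((|F|^2+|G|^2)\cosh a\big)-4W_0=4\big(|F'-\bar\omega U|^2+|G'-\omega V|^2\big)\cosh a\geq0 .$$
Integrating against $y\,dx\,dy$, we get $\langle K_af,f\rangle\le\cosh(\|a\|_\infty)\|f\|_2^2$. Since $K_a$ is linear in $a$, the upper bound follows by scaling.

\emph{Sharpness.} We repeat the construction of Section 7 with $\cosh m$ in place of $\Omega$. Now $Z=\cosh m-m\sinh m$, and $m_0$ is smaller than the positive zero of $Z$. At that zero $\sinh m=\lambda_*$.

Let $a_\nu$ and $\eps_\nu$ be as before. Start from $G_0=0$ and a Schwartz function $F_0=P_+F_0$ of norm one. Define $U_\nu,V_\nu$ from $a_\nu,F_\nu,G_\nu$ by \eqref{eq:UV}, and put
$$F_{\nu+1}=F_\nu+\eps_\nu U_\nu e_N,\qquad G_{\nu+1}=G_\nu+\eps_\nu V_\nu\bar e_N,\qquad f_\nu=F_\nu+G_\nu .$$
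In the definitions of $I_\nu(v)$ and $s_\nu$, replace $|f_\nu|^2$ by $R_\nu=|F_\nu|^2+|G_\nu|^2$. Let
$$L_\nu=\langle T[a_\nu]f_\nu,f_\nu\rangle-\int a_\nu\big(|F_\nu|^2-|G_\nu|^2\big).$$
By Lemma \ref{lem:limit} and the Riemann--Lebesgue lemma, as $N\to\infty$,
$$L_{\nu+1}-L_\nu\to\int\eps_\nu^2\,\Re\big(\bar G_\nu U_\nu-\bar F_\nu V_\nu\big)=\int\frac{\eps_\nu^2R_\nu}{2\cosh a_\nu}.$$
We also have $\Re(\bar F_\nu U_\nu+\bar G_\nu V_\nu)=-\frac12R_\nu\tanh a_\nu$ and $|U_\nu|^2+|V_\nu|^2=\frac14R_\nu$. Hence \eqref{eq:steps} holds for large $N$, with $R_\nu$ in place of $|f_\nu|^2$ and with
$$\mathcal Gv=\tfrac14v''-\tfrac12v'\tanh m+\tfrac14v,\qquad w=\frac1{2\cosh m}.$$
Differentiation shows that $\mathcal G1=\frac14$, $\mathcal GZ=0$ and $\mathcal G(m\sinh m)=w$, which is \eqref{eq:G}. The argument of Section 7.3 therefore shows that $I_\nu(1)$ is bounded, that $I_\nu(1)\geq1$, and that
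$$L_\nu=m_0\sinh m_0\cdot I_\nu(1)+O(\delta)+o(1).$$

By taking $N_\nu$ larger, we can also ensure that $\|P_-F_\nu\|_2+\|P_+G_\nu\|_2$ increases by at most $2^{-\nu}\delta$ at step $\nu$. Then $F_\nu$ and $G_\nu$ are within $2\delta$ of $P_+f_\nu$ and $P_-f_\nu$ in $L^2$. Thus
$$L_\nu=\langle K_{a_\nu}f_\nu,f_\nu\rangle+O(\delta),\qquad I_\nu(1)=\|f_\nu\|_2^2+O(\delta).$$
Letting $\nu\to\infty$ and then $\delta\to0$, we see that the best constant is at least $\sinh m_0$. This can be made arbitrarily close to $\lambda_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BA}
A. Agazzi, K. Astala, R. Ba\~nuelos et al., \textit{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.

\bibitem{BAKRY}
D. Bakry, \textit{\'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee}, S\'eminaire de Probabilit\'es XXI, Lecture Notes in Math. \textbf{1247}, Springer, 1987, 137--172.

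\bibitem{BOURGAIN}
J. Bourgain, \textit{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. \textbf{21} (1983), 163--168.

\bibitem{CAL1}
A. P. Calder\'on, \textit{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem{CAL2}
A. P. Calder\'on, \textit{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1324--1327.

\bibitem{CMM}
R. R. Coifman, A. McIntosh and Y. Meyer, \textit{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. \textbf{116} (1982), 361--387.

\bibitem{CM}
R. R. Coifman and Y. Meyer, \textit{On commutators of singular integrals and bilinear singular integrals}, Trans. Amer. Math. Soc. \textbf{212} (1975), 315--331.

\bibitem{DJ}
G. David and J.-L. Journ\'e, \textit{A boundedness criterion for generalized Calder\'on--Zygmund operators}, Ann. of Math. \textbf{120} (1984), 371--397.

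\bibitem{FULI}
X. Fu and D. Li, \textit{On the contractivity of the Riesz projection}, arXiv:2609.08603.

\bibitem{HV1}
B. Hollenbeck and I. E. Verbitsky, \textit{Best constants for the Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{HV2}
B. Hollenbeck and I. E. Verbitsky, \textit{Best constant inequalities involving the analytic and co-analytic projection}, Oper. Theory Adv. Appl. \textbf{202} (2010), 285--295.

\bibitem{IM}
T. Iwaniec and G. Martin, \textit{Riesz transforms and related singular integrals}, J. Reine Angew. Math. \textbf{473} (1996), 25--57.

\bibitem{KS}
N. Kerzman and E. M. Stein, \textit{The Cauchy kernel, the Szeg\H o kernel, and the Riemann mapping function}, Math. Ann. \textbf{236} (1978), 85--93.

\bibitem{LONG}
Z. Long, \textit{Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections}, arXiv:2610.10158.

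\bibitem{MEL}
P. Melentijevi\'c, \textit{Hollenbeck--Verbitsky conjecture on best constant inequalities for analytic and co-analytic projections}, Math. Ann. \textbf{388} (2024).

\bibitem{MURAI}
T. Murai, \textit{A Real Variable Method for the Cauchy Transform, and Analytic Capacity}, Lecture Notes in Math. \textbf{1307}, Springer, 1988.

\bibitem{PTW}
S. Petermichl, S. Treil and B. D. Wick, \textit{Carleson potentials and the reproducing kernel thesis for embedding theorems}, Illinois J. Math. \textbf{51} (2007), 1249--1263.

\bibitem{PICH}
S. K. Pichorides, \textit{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.

\bibitem{SEELEY}
R. T. Seeley, \textit{Complex powers of an elliptic operator}, Proc. Sympos. Pure Math. \textbf{10}, Amer. Math. Soc., 1967, 288--307.

\bibitem{VV}
V. Vasyunin and A. Volberg, \textit{The Bellman Function Technique in Harmonic Analysis}, Cambridge Stud. Adv. Math. \textbf{186}, Cambridge University Press, 2020.

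\end{thebibliography}
\end{document}
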